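\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\ind}[2]{\lVert #1:#2\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Totally disconnected, locally compact groups of\\ subexponential growth are elementary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every compactly generated, totally disconnected, locally compact, second countable group of subexponential growth is elementary. This answers a question of Wesolek. More precisely, in a Cayley--Abels graph of a non-elementary group, the orbits of a vertex stabilizer already grow exponentially.
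\end{abstract}

\section{Introduction}

A totally disconnected, locally compact, second countable (t.d.l.c.s.c.) group is \emph{elementary} if it can be obtained from profinite and discrete groups by repeatedly taking extensions and increasing unions of open subgroups. Wesolek introduced this class in \cite{Wes}. It excludes the class $\mathcal S$ of non-discrete, compactly generated, topologically simple t.d.l.c.s.c.\ groups.

The definition is algebraic, but a compactly generated group also has a geometry, and it is natural to ask how the two are related. For polynomial growth the answer is classical.

\begin{theorem}[Trofimov \cite{Tro}, Losert \cite{Los}]
A compactly generated, totally disconnected, locally compact group of polynomial growth has a compact open normal subgroup.
\end{theorem}

Cornulier \cite{Cor} showed that this fails for intermediate growth, which disproved a conjecture of Trofimov. His examples are wreath products, and they are elementary. This leads to the following question, recorded in \cite[Problem 9.7]{CM} and also raised in \cite[Section 5]{Cor}.

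\begin{question}[Wesolek]\label{q:main}
Is every compactly generated t.d.l.c.s.c.\ group of subexponential growth elementary?
\end{question}

Second countability is harmless here, since a compactly generated group is second countable modulo a compact normal subgroup. The closest published result that we know is due to Caprace, Reid and Willis \cite{CRW}. They prove that a group in $\mathcal S$ with non-trivial centralizer lattice is not amenable, so such a group has exponential growth. We answer Question \ref{q:main} in full, with no assumption on centralizers or on the existence of simple subquotients.

\begin{main}
Let $G$ be a compactly generated t.d.l.c.s.c.\ group that is not elementary. Let $X$ be a Cayley--Abels graph of $G$ and let $U$ be the stabilizer of a vertex $o$. There is $c>0$ such that, for every $n\in\mathbb N$, the ball of radius $n$ about $o$ contains a $U$-orbit with at least $e^{cn}$ vertices.

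In particular, every compactly generated t.d.l.c.s.c.\ group of subexponential growth is elementary.
\end{main}

To prove the theorem, we assume that the orbits grow subexponentially and study the finite groups that $U$ induces on balls. We find in them $p$-subgroups whose nilpotency class is exponential in the radius. This is a contradiction, because the class of a $p$-group of permutations is at most the size of its largest orbit.

Section 3 replaces $G$ by a sequence of monolithic groups, each generated, up to a compact subgroup, by elements from the monolith of the previous one. Lower bounds can then be passed from each group to its predecessor. Section 4 constructs canonical filtrations of pro-$p$ groups by minimizing a convex functional, and shows that they change little on passing to a subgroup of small index. Section 5 uses these tools to improve a linear lower bound three times: to an almost quadratic one, to a stretched exponential one, and finally to an exponential one.

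\section{Background}

This section fixes notation and collects the results that we quote. We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$, so that
\begin{equation}\label{eq:comm}
[xy,a]=[x,a]^y[y,a],\qquad [x,ab]=[x,b][x,a]^b .
\end{equation}
The lower central series of $K$ is denoted by $\gamma_i(K)$. For subgroups $A$ and $B$ of a group, put
\[
\ind AB=\log[A:A\cap B].
\]
This quantity increases with $A$. We use without comment the inequalities
\[
\ind A{B\cap B'}\le\ind AB+\ind A{B'},\qquad
\ind{A_0}{A_1\cap\dots\cap A_n}\le\sum_{i=1}^n\ind{A_{i-1}}{A_i}.
\]
The letter $C$ denotes positive constants that may change from line to line. They depend only on the locally compact groups and graphs under discussion.

\subsection{Totally disconnected, locally compact groups}

Let $G$ be a compactly generated t.d.l.c.s.c.\ group and $U$ a compact open subgroup. Then $G$ acts vertex-transitively on a connected graph $X$ of finite degree $d$, with $U$ the stabilizer of a vertex $o$. Such a graph is a \textbf{Cayley--Abels graph} of $G$; see \cite[Section 2]{RW}.

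Let $|g|$ be the distance from $o$ to $go$. For real $r\ge0$, let $U(r)$ be the pointwise stabilizer of the ball of radius $r$ about $o$. It is open and normal in $U$, and $U(r)^g\le U(r-|g|)$ when $r\ge|g|$.

\begin{defi}
We put $\Sigma=U\setminus U(2)$ and, for $z\in G$,
\[
m(r)=\max_{|g|\le r}\ind U{U^g},\qquad h(r)=\ind U{U(r)},\qquad
\rho(z,r)=\ind U{\{x\in U;\ [x,z]\in U(r)\}}.
\]
\end{defi}

The last set is an open subgroup by \eqref{eq:comm}. The largest $U$-orbit in the ball of radius $r$ has size $e^{m(r)}$. For $r\ge1$ we have $m(r)\le Dr$, where $D=\log(d+1)$, and $h(r)\le e^{Cr}$. The function $m$ is subadditive on the integers. Hence either $m(r)=o(r)$, or there is $c>0$ with $m(n)\ge cn$ for all $n\in\mathbb N$.

Let $O$ be a compactly generated open subgroup containing $U$, and let $\pi\colon O\to G'$ be a quotient map. Take a Cayley--Abels graph of $G'$ with vertex stabilizer $U'=\pi(U)$, and mark its data by primes. Every vertex within distance $r$ of $o'$ has the form $\pi(g)o'$ with $|g|\le Cr$. Therefore
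\begin{equation}\label{eq:quot}
m'(r)\le m(Cr),\qquad \pi(U(Cr))\le U'(r).
\end{equation}

\begin{lemma}\label{lem:move}
Let $z\in U(j)\setminus U(j+1)$, with $j\ge0$ an integer. There is a vertex $y$ within distance $j$ of $o$ such that, whenever $go=y$, we have $z^g\in\Sigma$ and $U(j)^g$ is a subnormal subgroup of $U$. In particular, if $z$ lies in the largest normal pro-$p$ subgroup $O_p(U)$, then so does $z^g$.
\end{lemma}

\begin{proof}
For $j\le1$ take $y=o$. Otherwise take a geodesic $o=y_0,\dots,y_{j+1}$ such that $z$ moves $y_{j+1}$, and put $y=y_{j-1}$. Let $F_i$ be the pointwise stabilizer of the ball of radius $j-i$ about $y_i$. For $i<j-1$ the group $F_{i+1}$ contains $F_i$ and fixes $y_i$, so it normalizes $F_i$. Finally, $F_{j-1}$ is normal in the stabilizer of $y$.
\end{proof}

\begin{lemma}\label{lem:ball}
Suppose $S\subset G$ is such that $So$ is the set of neighbours of $o$. If $x\in U$ and $[x,s]\in U(r)$ for all $s\in S$, then $x\in U(r)$.
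\end{lemma}

\begin{proof}
A vertex at distance $j$, with $1\le j\le r$, is $go$ for a product $g$ of $j$ elements of $S$. By \eqref{eq:comm} and induction, $[x,g]\in U(r-j+1)$. So $x^g\in U$, that is, $x$ fixes $go$.
\end{proof}

\subsection{Elementary groups}

The class of \textbf{elementary groups} is the smallest class of t.d.l.c.s.c.\ groups that contains the profinite and the discrete ones and is closed under extensions and countable increasing unions of open subgroups. Abelian t.d.l.c.s.c.\ groups are elementary.

\begin{theorem}[{\cite[Theorems 1.3 and 1.5]{Wes}}]\label{thm:wes}
A t.d.l.c.s.c.\ group with a continuous injective homomorphism to an elementary group is elementary. Every t.d.l.c.s.c.\ group has a largest elementary closed normal subgroup.
\end{theorem}

A \textbf{chief factor} of $G$ is a quotient $K/L$ of closed normal subgroups $L<K$ with no closed normal subgroup of $G$ strictly between them. The group $G$ is \textbf{monolithic} if it has a smallest non-trivial closed normal subgroup, called its \textbf{monolith}.

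\begin{theorem}[\cite{RW}]\label{thm:chief}
A compactly generated locally compact group has a finite series of closed normal subgroups in which each factor is compact, discrete or a chief factor.
\end{theorem}

\subsection{Finite groups}

We use the following known facts.
\begin{enumerate}
\item[(F1)] A product of normal subgroups of classes $c_1$ and $c_2$ has class at most $c_1+c_2$ (Fitting).
\item[(F2)] If $z_1,\dots,z_s$ generate a finite $p$-group $P$, then every element of $[P,P]$ has the form $[x_1,z_1]\cdots[x_s,z_s]$ \cite[Lemma 1.23]{DDMS}.
\item[(F3)] A $p$-group of permutations whose orbits have size at most $q$ has class and exponent at most $q$. Indeed, a Sylow $p$-subgroup of $\mathrm{Sym}(p^j)$ has class $p^{j-1}$ and exponent $p^j$.
\item[(F4)] The generalized Fitting subgroup $F^*(K)$ is the central product of the Fitting subgroup and the components of $K$, and it contains its own centralizer. The group $K$ is \emph{quasinilpotent} if $F^*(K)=K$. This property passes to normal subgroups, quotients and subdirect products, and $F^*(K)$ contains every subnormal quasinilpotent subgroup \cite[Section X.13]{HB}.
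\item[(F5)] For each $b$ there is $c$ such that a primitive group of degree $n$ whose composition factors have order at most $b$ has order at most $n^c$ \cite{BCP}.
\end{enumerate}

\section{Reducing to monolithic groups}

\subsection{Building a sequence of reduced groups}

\begin{defi}
A compactly generated t.d.l.c.s.c.\ group, given with a Cayley--Abels graph, is \textbf{reduced} if it is monolithic, its monolith is not elementary, and $m(r)=o(r)$.
\end{defi}

By \eqref{eq:quot} and the next lemma, the Main Theorem follows once we show that reduced groups do not exist.

\begin{lemma}\label{lem:mono}
A non-elementary compactly generated t.d.l.c.s.c.\ group $G$ has a monolithic quotient whose monolith is not elementary.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:chief}, $G$ has a non-elementary chief factor $K/L$. Let $Z$ be the centralizer of $K/L$ in $G$. As $K/L$ is not abelian, $K\cap Z=L$. If a closed normal subgroup $N$ properly contains $Z$, then $[N,K]\not\le L$, so $N\cap K>L$ and $K\le N$. Thus $G/Z$ has monolith $\overline{KZ}/Z$. The group $K/L$ injects continuously into this monolith, which is therefore not elementary.
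\end{proof}

For the rest of this section $G$ is reduced, with monolith $M$. Then $G$ is not discrete and has no non-trivial compact normal subgroup, so it acts faithfully on $X$. Since $U(j)/U(j+1)$ embeds in a power of $\mathrm{Sym}(d)$, the composition factors of $U$ have order at most $d!$. If $U(j)=U(j+1)$, then this group is normalized by all $g$ with $|g|\le1$, and hence by $G$. This is impossible, so
\begin{equation}\label{eq:linear}
h(r)\ge\lfloor r\rfloor\log 2 .
\end{equation}

\begin{lemma}\label{lem:partner}
There are a compact set $\Delta\subset G\setminus\{1\}$ containing $\Sigma$, and finitely many compact open sets $\Omega_i\subset G$, each meeting $M$, with the following property. For each $u\in\Sigma$ there is $i$ such that $uu^\theta u^{-1}(u^\theta)^{-1}\in\Delta$ for all $\theta\in\Omega_i$.
\end{lemma}

\begin{proof}
The largest elementary closed normal subgroup of $M$ is normal in $G$ and proper in $M$, so it is trivial. Hence $M$ has no non-trivial abelian normal subgroup. Also $C_G(M)=1$, since this centralizer does not contain $M$. If $u\in\Sigma$ commuted with all its $M$-conjugates, then $[M,u]$ would be an abelian normal subgroup of $M$, and $u$ would centralize $M$. So $u$ fails to commute with $u^\theta$ for some $\theta\in M$. The result follows by continuity and compactness of $\Sigma$.
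\end{proof}

We fix these sets, and call an element $\theta$ as in the lemma a \textbf{partner} of $u$. Partners have bounded length. We also put
\[
\rho(r)=\min_{z\in\Delta}\rho(z,r).
\]

The group $M$ is an increasing union of compactly generated open subgroups, so one of them, say $M_0$, is not elementary. Then $O=\langle U,M_0\rangle$ is open, compactly generated and not elementary, and $O=(O\cap M)U$. By Lemma \ref{lem:mono} and \eqref{eq:quot}, there is a quotient map $\pi\colon O\to G'$ onto a reduced group with $U'=\pi(U)$. We fix one and call $G'$ the \textbf{successor} of $G$. Its data are marked by primes. Everything that we prove for all reduced groups applies to $G'$ as well.

\begin{lemma}\label{lem:gen}
There is $k\in\mathbb N$ with the following property. For each $z\in\Delta$ there are a list $z_1,\dots,z_k$, closed under inversion, of elements $z_j=(z^{\pm1})^{g_j}$ with $|g_j|\le k$, and sets $S,\Theta\subset O$, such that:
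\begin{enumerate}
\item each element of $S\cup\Theta$ is a product of at most $k$ of the $z_j$;
\item $\pi(S)o'$ is the set of neighbours of $o'$;
\item each element of $\Sigma'$ has a partner in $\pi(\Theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G'=\pi(O\cap M)U'$. So $\pi(O\cap M)$ meets the open set $\{g;\ go'=y\}$ for each neighbour $y$ of $o'$. Its closure is a non-trivial normal subgroup and thus contains $M'$, so it also meets each $\Omega_i'$. The preimages of these finitely many sets are open subsets of $G$ meeting $M$.

The closure of the group generated by the conjugates of $z$ contains $M$. Hence each of these preimages contains a product of conjugates of $z^{\pm1}$. The same expressions work for all elements close to $z$, and compactness of $\Delta$ gives a uniform $k$.
\end{proof}

\subsection{Centralizers in finite quotients}

\begin{prop}\label{prop:rank}
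For large $r$ we have $h'(r/C)\le C(\rho(r)+1)$. In particular, $\rho(r)\ge r/C$ for large $r$.
\end{prop}

\begin{proof}
Choose $z\in\Delta$ and $H\le U$ with $\ind UH=\rho(r)$ and $[x,z]\in U(r)$ for all $x\in H$. Apply Lemma \ref{lem:gen} and put $H_1=U\cap\bigcap_jH^{g_j}$, so that $\ind U{H_1}\le C(\rho(r)+1)$. For $x\in H_1$ and $s\in S$, \eqref{eq:comm} gives $[x,s]\in U(r-C)$. By \eqref{eq:quot} and Lemma \ref{lem:ball}, $\pi(H_1)\le U'(r/C)$. This proves the first claim. The second follows from \eqref{eq:linear} applied to $G'$.
\end{proof}

Thus $m(r)=o(\rho(r))$. The next two lemmas give upper bounds for $\rho$ that we will play against this.

\begin{lemma}\label{lem:small}
Let $B\le U$ be normalized by an open subgroup $H\le U$. If $B\not\le U(r)$, then
\[
\rho(r)\le\ind B{U(2r)}+\ind UH+m(r).
\]
\end{lemma}

\begin{proof}
Take $z\in B\setminus U(r)$, and let $H_0$ be its centralizer in $H$ modulo $U(2r)$. Then $\ind H{H_0}\le\ind B{U(2r)}$. By Lemma \ref{lem:move}, $z^g\in\Sigma$ for some $g$ with $|g|\le r$. The group $U\cap H_0^g$ centralizes $z^g$ modulo $U(r)$.
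\end{proof}

The second lemma is a version of the classical fact that the stability group of a series of length two is abelian.

\begin{lemma}\label{lem:two}
Let $u_1\in\Sigma$ have partner $\theta$, and put $u_2=u_1^\theta$. Let $H\le U$ be open. For $i=1,2$, let $K_i\le A_i$ be compact subgroups of $G$, both normalized by $H$, with $u_i\in A_i$ and $K_i\le U$. Suppose that $r$ is large and $[K_i,u_j]\le U(r)$ for all $i,j$. Then
\[
\rho(r-C)\le\ind UH+\ind{A_1}{K_1}+\ind{A_2}{K_2}.
\]
\end{lemma}

\begin{proof}
The group $H$ acts by conjugation on $A_i/K_i$. Let $H_0$ be the stabilizer of both $u_1K_1$ and $u_2K_2$. Then $\ind U{H_0}$ is at most the right-hand side above. Let $x\in H_0$, so that $a=[x,u_1]\in K_1$ and $b=[x,u_2]\in K_2$.

We compute modulo $U(r)$, where $u_1$ and $u_2$ fix every element of $K_1\cup K_2$. Since $b^{x^{-1}}\in K_2$ and $x^{u_1}=xa$,
\[
b^{x^{-1}}\equiv (b^{x^{-1}})^{u_1}\equiv b^{a^{-1}x^{-1}}.
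\]
So $ab\equiv ba$, and $x^{u_1u_2}\equiv xba\equiv xab\equiv x^{u_2u_1}$. Conjugating by $u_1^{-1}u_2^{-1}$ gives $[x,z]\in U(r-C)$, where $z=u_1u_2u_1^{-1}u_2^{-1}\in\Delta$.
\end{proof}

\subsection{Finding a pro-$p$ subgroup}

The group $U$ need not be virtually pro-$p$. We show that it has a normal pro-$p$ subgroup that serves equally well. The use of subnormal ball stabilizers is in the spirit of the Thompson--Wielandt theorem.

\begin{prop}\label{prop:P}
There is a prime $p$ such that $O_p(U)$ meets $\Sigma$.
\end{prop}

\begin{proof}
We first show that $F^*(U/U(n))$ has non-trivial image in $U/U(2)$ for every $n\ge2$. Suppose this fails for some $n$. Put $L_0=U$, and let $L_{i+1}$ be the intersection of the open normal subgroups of $L_i$ with quasinilpotent quotient. Suppose $L_i\not\le U(r)$. Apply Lemma \ref{lem:move} with the largest $j$ such that $L_i\le U(j)$. It gives $g$ with $|g|\le r$ such that $L_i^g$ is subnormal in $U$ and meets $\Sigma$. By (F4), the image of $L_i^g$ in $U/U(n)$ is not quasinilpotent. Hence $L_{i+1}\not\le U(r+n)$. By induction, $L_i\not\le U(1+in)$ for all $i$.

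On the other hand, a permutation group with orbits of size at most $q$ and composition factors of order at most $d!$ has a normal series with at most $C\log q$ factors, all quasinilpotent. To see this, pass to a transitive constituent, apply (F5) to its action on a system of maximal blocks, and use induction for the kernel. Thus $i\le Cm(1+in)$ for all $i$, contradicting $m(r)=o(r)$.

Now suppose that a component of $U/U(n)$ has non-trivial image in $U/U(2)$. Its distinct conjugates commute and are perfect, so they have distinct images. Hence there are boundedly many of them. Their order is also bounded, as they are perfect central extensions of simple groups of bounded order. This gives $\rho(n)\le C$, which is false for large $n$.

So for infinitely many $n$ and a fixed prime $p$, the group $O_p(U/U(n))$ has non-trivial image in $U/U(2)$. The preimages of these groups in $U$ decrease to $O_p(U)$, and $\Sigma$ is compact.
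\end{proof}

\begin{prop}\label{prop:Pindex}
Let $P=O_p(U)$. Then $\ind P{P^g}\le Cm(|g|)$ for all $g\in G$.
\end{prop}

\begin{proof}
The group $P\cap U^g$ is a normal pro-$p$ subgroup of $U\cap U^g$, and both $\ind P{U^g}$ and $\ind{U^g}U$ are at most $m(|g|)$. Passing to finite quotients of $U^g$, it is enough to prove the following. Let $K$ be a finite group with composition factors of order at most $d!$, let $H\le K$ have index at most $n$, and let $Q$ be a normal $p$-subgroup of $H$. Then $\ind Q{O_p(K)}\le C\log n$.

We may assume $O_p(K)=1$, so the Fitting subgroup $F$ has order prime to $p$. Then $[Q,H\cap F]\le Q\cap F=1$. Let $V$ be the Frattini quotient of $F$. By coprime action, $Q/C_Q(F)$ acts faithfully on $[V,Q]$, and $|[V,Q]|=[V:C_V(Q)]\le n$. Only boundedly many primes $q\ne p$ occur, and a Sylow $p$-subgroup of $\mathrm{GL}_j(q)$ has order at most $C^j$. Therefore $|Q/C_Q(F)|\le n^C$.

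Let $S_1,\dots,S_l$ be the components of $K$, let $Y$ be their product, and let $Z$ be the centre of $Y$. The group $H\cap Y$ covers all but at most $\log_2n$ factors of the series $(S_i\cdots S_lZ)_i$, and likewise for the series $(S_1\cdots S_iZ)_i$. If it covers the factor corresponding to $S_i$ in both series, then taking commutators gives $S_i\le H$. In that case $S_i$ is a component of $H$, so it commutes with $Q$. Thus $Q/C_Q(Y)$ acts faithfully on a product of at most $2\log_2n$ components of bounded order. A Sylow $p$-subgroup of $\mathrm{Sym}(j)$ has order at most $2^j$, so $|Q/C_Q(Y)|\le n^C$. Finally, $C_Q(FY)=1$ by (F4).
\end{proof}

\section{Weights on pro-$p$ groups}

This section is independent of Section 3. Our weights are real-indexed versions of the $N$-series of Lazard \cite{Laz}. The idea of selecting a canonical filtration by strict convexity comes from Kempf's work \cite{Kem} and from Harder--Narasimhan theory; see \cite{Cnt} for the setting of modular lattices.

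\subsection{Optimal weights}

\begin{defi}
A \textbf{weight} on a pro-$p$ group $P$ is a function $w\colon P\to[0,\infty]$ whose level sets $w_a=\{x;\ w(x)\ge a\}$, for $a\in[0,\infty]$, are open normal subgroups satisfying $[w_a,w_b]\le w_{a+b}$. We put
\[
\Phi(w)=\int_0^\infty e^{-a}\ind P{w_a}\,da .
\]
\end{defi}

For example, a finite $p$-group $P$ has the \emph{lower central weight}, equal to $i$ on $\gamma_i(P)\setminus\gamma_{i+1}(P)$. Positive multiples of weights are weights. If $v$ and $w$ are weights, then so are $\min(v,w)$ and the \emph{midpoint} $v*w$, defined by
\[
(v*w)_c=\prod_{a+b\ge2c}(v_a\cap w_b).
\]

Choose an open normal subgroup $Z\le v_\infty\cap w_\infty$. Two chains in a modular lattice generate a distributive lattice \cite[Chapter III]{Bir}. Applied to the level sets, this gives a finitely supported measure $\mu$ on $[0,\infty]^2$, of total mass $\ind PZ$, such that
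\[
\mu(T)=\log\Big[\prod_{(a,b)\in T}(v_a\cap w_b):Z\Big]
\]
for every non-empty upward closed set $T$. The values of $\Phi$ at $v$, $w$, $v*w$ and $\min(v,w)$ are then the $\mu$-integrals of $e^{-a}$, $e^{-b}$, $e^{-(a+b)/2}$ and $\max(e^{-a},e^{-b})$. In particular,
\begin{equation}\label{eq:J}
J(v,w):=\Phi(v)+\Phi(w)-2\Phi(v*w)=\int(e^{-a/2}-e^{-b/2})^2\,d\mu ,
\end{equation}
which is positive unless $v=w$.

We add to $\Phi$ a \textbf{cost} $L$ of one of the following two kinds.
\begin{enumerate}
\item[(A)] Given open normal subgroups $N_1\ge N_2\ge\cdots$ of $P$, numbers $\lambda,\varepsilon>0$ and $R\in\mathbb N$,
\[
L(w)=\lambda\sum_{r=1}^Re^{-\varepsilon r}\int_0^\infty\ind{w_a}{N_r}\,da .
\]
\item[(B)] Given $b\ge0$, with $P$ finite, $L(w)=0$ if $w_a=1$ for all $a>b$, and $L(w)=\infty$ otherwise.
\end{enumerate}
The same formulas define $L$ for weights on open subgroups of $P$. Both costs are monotone, are invariant under conjugation by $P$, and depend only on the subgroups $w_a$ with $a>0$. Both satisfy
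\begin{equation}\label{eq:convex}
2L(v*w)\le L(v)+L(w).
\end{equation}
This is clear for (B). For (A), the level sets of $v*w$ map into those of the midpoint of the images of $v$ and $w$ in $P/N_r$. Computing with the measure attached to these images shows that the integral for their midpoint is the average of the integrals for $v$ and $w$.

The \textbf{energy} of a weight is $I(w)=\Phi(w)+L(w)$. Write $I_Q$ for the infimum of the energies of the weights on an open subgroup $Q$. A weight $w$ on $Q$ is \textbf{$t$-optimal} if $I(w)\le I_Q+t$, and \textbf{optimal} if $I(w)=I_Q$.

\begin{lemma}\label{lem:opt}
Every open subgroup $Q\le P$ has a unique optimal weight. In case (A) it is infinite on $Q\cap N_R$. Moreover
\[
I_P\le I_Q+\ind PQ,
\]
and a $t$-optimal weight on $P$ restricts to a $(t+\ind PQ)$-optimal weight on $Q$.
\end{lemma}

\begin{proof}
In case (A), multiplying all level sets by $Q\cap N_R$ does not increase the energy. So in both cases we may minimize over the weights of a finite group. These form a compact space, on which $I$ is lower semicontinuous and somewhere finite. Hence a minimum exists. It is unique by \eqref{eq:J} and \eqref{eq:convex}.

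Since $Q$ is subnormal in $P$, it is enough to prove the inequality when $Q$ is normal. By uniqueness, the optimal weight of $Q$ is then $P$-invariant. Its extension by zero is a weight on $P$ with the same cost, and $\Phi$ increases by $\ind PQ$. The last claim follows because restriction increases neither $\Phi$ nor $L$.
\end{proof}

The following consequence is related to the theorems of Chermak--Delgado \cite{CD} and Khukhro--Makarenko \cite{KM}. What matters for us is that the bound on $j$ does not depend on $c$.

\begin{coro}\label{cor:loss}
Let $P\ne1$ be a finite $p$-group with a subgroup $Q$ of class at most $c$. If $j\ge4\ind PQ+5$, then $\gamma_j(P)$ has class at most $c\,(2+\log\log|P|)$.
\end{coro}

\begin{proof}
Put $\ell=2+\log\log|P|$ and use cost (B) with $b=c\ell$. The lower central weight of $Q$, multiplied by $\ell$, has energy at most $e^{-\ell}\log|Q|\le1$. So the optimal weight $w$ on $P$ satisfies
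\[
e^{-1}\ind P{w_1}\le\Phi(w)\le1+\ind PQ .
\]
Hence $P/w_1$ has composition length at most $4+4\ind PQ$, and $\gamma_j(P)\le w_1$. Finally, $\gamma_i(w_1)\le w_i=1$ for $i>c\ell$.
\end{proof}

\subsection{Comparing two optimal weights}

The next estimate is modelled on the cut-off argument that proves Liouville theorems under quadratic volume growth, as in \cite{CY}.

\begin{lemma}\label{lem:stable}
Fix $k\in\mathbb N$, and let $R$ be large in terms of $k$. Put
\[
\eta=R^2/(\log R)^3,\qquad \varepsilon=10(\log R)/R,
\]
and let $0<\lambda\le R^2$. Let $(N_r)$ and $(N'_r)$ be descending chains of open normal subgroups of a pro-$p$ group $Q$ such that
\[
N_{r+k}\le N'_r,\qquad N'_{r+k}\le N_r,\qquad \ind Q{N_{2R}}\le\eta .
\]
Let $L$ and $L'$ be the corresponding costs of kind (A). Suppose that $v$ is $t$-optimal for $L$, that $w$ is $t$-optimal for $L'$, and that both are infinite on $N_{2R}$. Then, with an absolute constant $C$,
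\[
\ind{v_a}{w_{a-1/2}}\le C(t+1)\qquad\text{for }a\in\{1,\tfrac32\}.
\]
\end{lemma}

\begin{proof}
Since $N_{2R}\le N_R\cap N'_R$, we may assume $N_{2R}=1$. Let $f$ be the lower central weight of $Q$ multiplied by $2\log R$. Then $f\ge2$, $\Phi(f)\le1$, and $f\le R^2$ away from the identity. Replace $v$ and $w$ by $\min(v,f)$ and $\min(w,f)$. This does not change the level sets in the conclusion. The new weights are $s$-optimal, where $s=t+1$, and are at most $R^2$ away from the identity.

Let $J=J(v,w)$, and let $I,I'$ be the two energies. By \eqref{eq:J} and \eqref{eq:convex},
\[
J\le I(v)+I(w)-2I(v*w)\le I(w)-I(v)+2s .
\]
Similarly $J\le I'(v)-I'(w)+2s$. Adding these gives
\begin{equation}\label{eq:sum}
2J\le4s+\big(L(w)-L'(w)\big)+\big(L'(v)-L(v)\big).
\end{equation}

Put $u=\min(v,w)$. Then
\[
L(w)-L(u)=\lambda\sum_{r=1}^Re^{-\varepsilon r}\int_0^\infty\log[w_aN_r:u_aN_r]\,da .
\]
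The index can only increase if $N_r$ is replaced by its subgroup $N'_{r+k}$. The terms with $r>R-k$ contribute at most $k\lambda e^{-\varepsilon(R-k)}R^2\eta\le1$. Therefore
\[
L(w)-L(u)\le e^{\varepsilon k}\big(L'(w)-L'(u)\big)+1 .
\]
As $w$ is $s$-optimal for $L'$, we also have $L'(w)-L'(u)\le\Phi(u)-\Phi(w)+s$. With $\sigma=e^{\varepsilon k}-1$, it follows that
\[
L(w)-L'(w)\le L(u)-L'(u)+\sigma\big(\Phi(u)-\Phi(w)+s\big)+1 .
\]
The same holds with $(v,L)$ and $(w,L')$ interchanged. Substituting both inequalities in \eqref{eq:sum},
\[
2J\le4s+2+2\sigma s+\sigma\big(2\Phi(u)-\Phi(v)-\Phi(w)\big).
\]
By the Cauchy--Schwarz inequality,
\[
2\Phi(u)-\Phi(v)-\Phi(w)=\int|e^{-a}-e^{-b}|\,d\mu\le2\sqrt{J\eta}.
\]
Now $\sigma\sqrt\eta\to0$ as $R\to\infty$. So $2J\le6s+2+\sqrt J$ for large $R$, and $J\le Cs$. Finally, $\ind{v_a}{w_{a-1/2}}$ is the measure of $[a,\infty]\times[0,a-\frac12)$. On this set the integrand in \eqref{eq:J} is bounded below by a positive absolute constant.
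\end{proof}

\subsection{Subgroups with few generators}

\begin{lemma}\label{lem:few}
Let $P$ be a finite $p$-group of permutations with orbits of size at most $q$, generated by a set $S$. Then some subset of $S$ with at most $\log_2q$ elements generates a subgroup of the same class as $P$.
\end{lemma}

\begin{proof}
The class $c$ of $P$ is attained on some orbit, so we may assume that $P$ is transitive and non-trivial. Let $\mathfrak L=\bigoplus_i\gamma_i(P)/\gamma_{i+1}(P)$ be the associated Lie ring. It is generated by the images of the elements of $S$ in degree one. A point stabilizer $H$ gives a graded subring $\mathfrak H$ of index $[P:H]\le q$.

Let $\mathfrak A$ be a subring with $\mathfrak A+\mathfrak H\ne\mathfrak L$. We claim that adjoining a suitable element of $S$ to $\mathfrak A$ strictly enlarges $\mathfrak A+\mathfrak H$. Let $\mathfrak B$ be the largest additive subgroup of $\mathfrak A+\mathfrak H$ with $[\mathfrak B,\mathfrak A]\subset\mathfrak B$. It contains $\mathfrak A$, so $\mathfrak B=\mathfrak A+(\mathfrak B\cap\mathfrak H)$. Hence
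\[
[\mathfrak B,\mathfrak B]\subset[\mathfrak B,\mathfrak A]+[\mathfrak H,\mathfrak H]\subset\mathfrak A+\mathfrak H .
\]
By the Jacobi identity, $[\mathfrak B,\mathfrak B]$ is stable under brackets with $\mathfrak A$, so it lies in $\mathfrak B$. Thus $\mathfrak B$ is a proper subring, and it omits the image of some $s\in S$. By maximality of $\mathfrak B$, the subring generated by $\mathfrak A$ and this image is not contained in $\mathfrak A+\mathfrak H$. This proves the claim.

Starting from $\mathfrak A=0$, we obtain $S_0\subset S$ with $|S_0|\le\log_2q$ that generates a graded subring $\mathfrak A$ with $\mathfrak A+\mathfrak H=\mathfrak L$. The non-trivial normal subgroup $\gamma_c(P)$ is not contained in $H$. So $\mathfrak A$ is non-zero in degree $c$, and $\gamma_c(\langle S_0\rangle)\ne1$.
\end{proof}

\begin{lemma}\label{lem:product}
Let the finite $p$-group $P$ be generated by $z_1,\dots,z_s$. Suppose that each $z_i$ has order at most $e^t$ and lies in a subgroup $A_i$ of class at most $c$ with $\ind P{N_P(A_i)}\le t$. Then $P$ has a subgroup $Q$ of class at most $sc$ with $\ind PQ\le3s^2t$.
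\end{lemma}

\begin{proof}
Let $Y_i$ be the product of the conjugacy classes of $z_1^{-1},\dots,z_i^{-1}$, with $Y_0=\{1\}$. Since $[x,z_i]=(z_i^{-1})^xz_i$, (F2) gives $|Y_s|\ge|[P,P]|$. Starting from $Q_0=1$, we build subgroups $Q_j$ of class at most $jc$ such that $\ind P{N_P(Q_j)}\le jt$ and
\[
|Y_{s-j}Q_j|\ge e^{-(j+1)t}\,|Y_{s-j+1}Q_{j-1}| .
\]

The last conjugacy class in $Y_{s-j+1}$ is covered by at most $e^t$ conjugates of $A_{s-j+1}$. So one of them, say $B$, satisfies $|Y_{s-j}BQ_{j-1}|\ge e^{-t}|Y_{s-j+1}Q_{j-1}|$. Put
\[
H=N_P(B)\cap N_P(Q_{j-1}),\qquad Q_j=(B\cap H)(Q_{j-1}\cap H).
\]
Both factors are normal in $H$, which gives the bounds on the class and the normalizer. We have $\ind BH\le(j-1)t$ and $\ind{Q_{j-1}}H\le t$, and $Y_{s-j}$ is invariant under conjugation. Hence $Y_{s-j}BQ_{j-1}$ is covered by at most $e^{jt}$ sets of the form $xY_{s-j}Q_jy$. This completes the construction.

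It follows that $|Q_s|\ge e^{-2s^2t}|[P,P]|$. As $|P/[P,P]|\le e^{st}$, we can take $Q=Q_s$.
\end{proof}

\section{Building subgroups of large nilpotency class}

Throughout this section $G$ is reduced and $P=O_p(U)$ is given by Proposition \ref{prop:P}.

\subsection{An almost quadratic bound}

\begin{prop}\label{prop:quad}
We have $h(r)\ge r^{2-o(1)}$ and $\rho(r)\ge r^{2-o(1)}$ as $r\to\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:rank}, the second bound follows from the first one applied to the successor. So we prove the first.

Fix a large integer $n$ and put $\tau=m(6n)+1$. The constants $C$ below do not depend on $n$. Since $\tau=o(n)$, Proposition \ref{prop:rank} allows us to choose $n$ so that
\begin{equation}\label{eq:n}
\rho(n-C)>C\tau
\end{equation}
for all of them. Let $R$ be large in terms of $n$, and let $\eta$ and $\varepsilon$ be as in Lemma \ref{lem:stable}. We assume $h(2R)\le\eta$ and derive a contradiction.

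\emph{Step 1: choosing two weights.} Consider cost (A) on $P$ with $N_r=P\cap U(r)$ and a varying parameter $\lambda$. By uniqueness, the level sets of the optimal weight are normal in $U$. Its energy is at most $\eta$, as one sees from the weight that is $\infty$ on $N_R$ and $0$ elsewhere.

As $\lambda\to0$ the optimal energy tends to $0$, as one sees from large multiples of the lower central weight of $P/N_R$. So for small $\lambda$ the level set at $1$ is all of $P$, and is not contained in $U(2n)$. For $\lambda=R^2$ this level set is contained in $U(2n)$, since otherwise the cost would be at least $R^2e^{-2n\varepsilon}\log2>\eta$. Hence there are $\lambda<\lambda'\le R^2$ with $\lambda'\le(1+1/\eta)\lambda$ whose respective optimal weights $v$ and $w$ satisfy
\[
v_1\not\le U(2n),\qquad w_1\le U(2n).
\]
The energies for $\lambda$ and $\lambda'$ differ by a factor of at most $1+1/\eta$. So $w$ is $1$-optimal for $\lambda$.

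\emph{Step 2: comparing their conjugates.} Let $|g|,|g'|\le3n$ and $Q=P^g\cap P^{g'}$. By Proposition \ref{prop:Pindex}, both $\ind{P^g}Q$ and $\ind{P^{g'}}Q$ are at most $C\tau$. By Lemma \ref{lem:opt}, the conjugates of $v$ and $w$ by $g$ restrict to $C\tau$-optimal weights on $Q$ for the chain $(Q\cap U(r)^g)_r$. The same holds for $g'$. These two chains satisfy the hypotheses of Lemma \ref{lem:stable} with $k=6n$. We conclude that
\begin{equation}\label{eq:close}
\ind{v_1^g}{v_{1/2}^{g'}}\le C\tau,\qquad \ind{v_{3/2}^g}{w_1}\le C\tau .
\end{equation}

\emph{Step 3: the contradiction.} Take $u\in v_1\setminus U(2n)$. By Lemma \ref{lem:move} there is $g_1$ with $|g_1|\le2n$ and $u_1=u^{g_1}\in\Sigma$. Let $\theta$ be a partner of $u_1$, and put $g_2=g_1\theta$ and $u_2=u^{g_2}$. Then $|g_2|\le3n$. Let $H=U\cap U^{g_1}\cap U^{g_2}$, so that $\ind UH\le2\tau$.

The group $B_j=v_{3/2}^{g_j}\cap U$ is normalized by $H$. Since $w_1\le U(2n)$, \eqref{eq:close} gives $\ind{B_j}{U(2n)}\le C\tau$. By Lemma \ref{lem:small} and \eqref{eq:n}, it follows that $B_j\le U(n)$.

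Let $C_0$ be a bound for $|u_1|$ and $|u_2|$ that is independent of $n$, and put
\[
A_i=v_1^{g_i},\qquad K_i=A_i\cap v_{1/2}^{g_1}\cap v_{1/2}^{g_2}\cap U(C_0).
\]
These groups are normalized by $H$, and $\ind{A_i}{K_i}\le C\tau$ by \eqref{eq:close}. As $u_j\in v_1^{g_j}$, we have $[K_i,u_j]\le v_{3/2}^{g_j}$. We also have $[K_i,u_j]\le U$, by the choice of $C_0$. Thus $[K_i,u_j]\le B_j\le U(n)$. Lemma \ref{lem:two} now gives $\rho(n-C)\le C\tau$, contradicting \eqref{eq:n}.
\end{proof}

\subsection{Finding non-commuting conjugates}

Products of conjugates and Fitting's theorem are used in \cite{CRW} to exclude abelian compact subgroups with open normalizer from groups in $\mathcal S$. We need a quantitative statement, and we obtain it by working in the successor. Below, $\langle z^H\rangle$ is the closed subgroup generated by the $H$-conjugates of $z$.

\begin{prop}\label{prop:noncomm}
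There is $\delta\in(0,1)$ such that the following holds for all large $t$. If $z\in\Sigma$ and $H\le U$ is open with $\ind UH\le t$, then $\langle z^H\rangle$ is not abelian modulo $U(t^{1-\delta})$.
\end{prop}

\begin{proof}
Take $k,z_j,g_j,S,\Theta$ from Lemma \ref{lem:gen}, and put
\[
\delta=3^{-k-2},\qquad r_i=t^{1-3^{-i}}\quad(1\le i\le k+1).
\]
Suppose that $\langle z^H\rangle$ is abelian modulo $U(t^{1-\delta})$. Define
\[
H_1=U\cap\bigcap_{j=1}^kH^{g_j},\qquad E=\prod_{j=1}^k\big(\langle z^H\rangle^{g_j}\cap H_1\big).
\]
Then $\ind U{H_1}\le Ct$. Each factor of $E$ is normal in $H_1$ and abelian modulo $U(t^{1-\delta}-k)$. By (F1) and \eqref{eq:quot}, for large $t$,
\begin{equation}\label{eq:nil}
\gamma_{k+1}(\pi(E))\le U'(r_{k+1}).
\end{equation}

Let $\beta$ be a word of length $n\ge1$ in the $z_j$. Let $H_\beta$ be the group of all $x\in H_1$ such that $x^\alpha\in H_1$ for every prefix $\alpha$ of $\beta$. Since $\ind{H_1}{H_1^{z_j}}\le Ct$ for all $j$, we have $\ind{H_1}{H_\beta}\le Cnt$. If $x$ and $x^{z_j}$ both lie in $H_1$, then $[x,z_j]$ lies in the $j$-th factor of $E$. By induction, $x^\beta\in xE$ for all $x\in H_\beta$. In particular $(E\cap H_\beta)^\beta\le E$, so
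\begin{equation}\label{eq:drift}
\ind{E^\beta}E\le Cnt .
\end{equation}

If $\pi(E)\le U'(r_1)$, then Lemma \ref{lem:ball} shows that $\pi(\bigcap_{s\in S}H_s)\le U'(r_1)$. This gives $h'(t^{2/3})\le Ct$, contrary to Proposition \ref{prop:quad}. So by \eqref{eq:nil} there is $i\le k$ with
\[
\gamma_i(\pi(E))\not\le U'(r_i),\qquad \gamma_{i+1}(\pi(E))\le U'(r_{i+1}).
\]
Take $u\in\gamma_i(\pi(E))\setminus U'(r_i)$. By Lemma \ref{lem:move}, there is a product $\beta_1$ of at most $r_i$ elements of $S$ with $u^{\pi(\beta_1)}\in\Sigma'$. Choose $\theta\in\Theta$ such that $\pi(\theta)$ is a partner of this element, and let $\beta_2=\beta_1\theta$. For $j=1,2$ put
\[
u_j=u^{\pi(\beta_j)},\qquad A_j=\pi(E^{\beta_j}),\qquad K_j=A_1\cap A_2\cap U' .
\]
These groups are normalized by $H_2=U'\cap\pi(H_1^{\beta_1})\cap\pi(H_1^{\beta_2})$, and $\ind{U'}{H_2}\le Ct$. Applying \eqref{eq:drift} to $\beta_1\beta_2^{-1}$ and its inverse gives $\ind{A_j}{K_j}\le Ctr_i$. Finally,
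\[
[K_1,u_j]\le\gamma_{i+1}(A_j)\le U'(r_{i+1}-r_i-C).
\]
Lemma \ref{lem:two}, applied in $G'$, yields $\rho'(r_{i+1}/2)\le Ctr_i$. By Proposition \ref{prop:quad} this means
\[
t^{\,2-\frac23 3^{-i}-o(1)}\le C\,t^{\,2-3^{-i}},
\]
which is false for large $t$.
\end{proof}

\subsection{Reaching exponential growth}

\begin{defi}
For $t\ge0$ and $r\ge2$, let $\kappa(t,r)$ be the least nilpotency class of $\langle z^H\rangle$ modulo $U(r)$, over all $z\in\Sigma\cap P$ and all open $H\le U$ with $\ind UH\le t$.
\end{defi}

The function $\kappa$ is at least $1$, non-increasing in $t$ and non-decreasing in $r$. By (F3),
\begin{equation}\label{eq:upper}
\log\kappa(t,r)\le m(r).
\end{equation}
Recall that $m(r)\le Dr$.

\begin{lemma}\label{lem:compose}
Let $a,b\ge2$. If $x\in P\setminus U(a)$ and $H\le U$ is open with $\ind UH\le t$, then $\langle x^H\rangle$ has class at least $\kappa(t+Da,b)$ modulo $U(a+b)$. Consequently,
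\[
\kappa(t,a+b)\ge\kappa(t,a)\,\kappa(t+Da,b).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:move}, $x^g\in\Sigma\cap P$ for some $g$ with $|g|\le a$. We have $\ind U{H^g}\le t+Da$ and $U(a+b)^g\le U(b)$. This proves the first claim. For the second, let $z\in\Sigma\cap P$ and $N=\langle z^H\rangle$. Apply the first claim to some $x\in\gamma_{\kappa(t,a)}(N)\setminus U(a)$, and use $\gamma_j(\gamma_i(N))\le\gamma_{ij}(N)$.
\end{proof}

This inequality increases the radius but not the permitted index. The next lemma increases the index at a polynomial price.

\begin{lemma}\label{lem:boost}
Let $a,b\ge2$ and $n=a+b$. If $n$ is large and $\kappa(0,a)\ge n^6$, then
\[
\kappa(2Dn,n)\ge n^{-4}\,\kappa(Da,b).
\]
\end{lemma}

\begin{proof}
Let $z\in\Sigma\cap P$ and $\ind UH\le2Dn$, and let $c$ be the class of $\langle z^H\rangle$ modulo $U(n)$. Put $j=\kappa(0,a)$. All orbits of $U$ in the ball of radius $n$ have size at most $e^{Dn}$.

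By Lemma \ref{lem:few}, some subgroup $N_1$ generated by at most $2Dn$ $U$-conjugates of $z$ has class at least $j$ modulo $U(a)$. Take $x\in\gamma_j(N_1)\setminus U(a)$. By Lemmas \ref{lem:compose} and \ref{lem:few}, there are at most $2Dn$ elements $y_i\in U$ such that the $x^{y_i}$ generate a group of class at least $\kappa(Da,b)$ modulo $U(n)$. Let $N$ be the image in $U/U(n)$ of the group generated by all the $N_1^{y_i}$. Then $N$ is a $p$-group generated by $s\le Cn^2$ conjugates of the image of $z$, and $\gamma_j(N)$ has class at least $\kappa(Da,b)$.

Each generator $z^y$ lies in the intersection of $N$ with the image of $\langle z^H\rangle^y$. This subgroup has class at most $c$, and its normalizer in $N$ has index at most $e^{2Dn}$. By Lemma \ref{lem:product}, $N$ has a subgroup $Q$ of class at most $sc$ with $\ind NQ\le Cn^5$. Since $j\ge n^6$ and $\log\log|N|\le\log h(n)\le Cn$, Corollary \ref{cor:loss} shows that $\gamma_j(N)$ has class at most $Cn^3c$. The result follows.
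\end{proof}

\begin{proof}[Proof of the Main Theorem]
If the theorem fails, then $m(r)=o(r)$ by subadditivity. By Lemma \ref{lem:mono} and \eqref{eq:quot} we may assume that $G$ is reduced. Put
\[
f(R)=\log\kappa(2DR,R).
\]
Let $R$ be large, $r=(3DR)^{1-\delta}$ and $j=\lfloor R/r\rfloor$. Repeated use of Lemma \ref{lem:compose}, followed by Proposition \ref{prop:noncomm}, gives
\[
\kappa(2DR,R)\ge\kappa(3DR,r)^j\ge2^j .
\]
Hence $f(R)\ge R^{\delta/2}$ for all large $R$.

In particular, $\kappa(0,\sqrt R)$ grows faster than any power of $R$. So Lemma \ref{lem:boost} applies with $a=\sqrt R$ and $b=2R$. By Lemma \ref{lem:compose},
\[
\kappa(D\sqrt R,2R)\ge\kappa(DR,2R)\ge\kappa(DR,R)\,\kappa(2DR,R)\ge e^{2f(R)} .
\]
Therefore, for all large $R$,
\[
f(2R+\sqrt R)\ge2f(R)-4\log(2R+\sqrt R).
\]

Choose $R_0$ large and put $R_{i+1}=2R_i+\sqrt{R_i}$. Since $R_i\ge2^i$, the product of the factors $1+1/(2\sqrt{R_i})$ is bounded by an absolute constant. So $R_i\le C2^iR_0$. Then
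\[
2^{-i}f(R_i)\ge f(R_0)-4\sum_{l\ge1}2^{-l}\log R_l\ge R_0^{\delta/2}-C\log R_0\ge1 .
\]
By \eqref{eq:upper}, $m(R_i)\ge f(R_i)\ge2^i\ge R_i/(CR_0)$ for all $i$. This contradicts $m(r)=o(r)$.

The last assertion of the theorem follows because $G$ has subexponential growth exactly when its Cayley--Abels graphs do.
\end{proof}

\section{Last comments}

\subsection{Graphs of subexponential growth}

A connected, locally finite graph is a Cayley--Abels graph for each of its closed vertex-transitive groups of automorphisms, and these groups are compactly generated and second countable. So the Main Theorem can be read as a statement about graphs.

\begin{coro}
The automorphism group of a connected, locally finite, vertex-transitive graph of subexponential growth is elementary.
\end{coro}

By Cornulier's examples \cite{Cor}, one cannot replace ``elementary'' by ``compact-by-discrete'' here.

\subsection{Further questions}

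Our proof passes to a successor three times, and it gives no finite bound on the decomposition rank defined in \cite{Wes}.

\begin{question}
Does every compactly generated t.d.l.c.s.c.\ group of subexponential growth have finite decomposition rank?
\end{question}

The Main Theorem gives elements $g_n$ of length at most $n$ for which $[U:U\cap U^{g_n}]$ grows exponentially. It does not show that they can be taken to be powers of one element. That is the content of the following question from \cite[Problem 9.4]{CM} and \cite[Section 5]{CW}, which we do not settle.

\begin{question}
Does every non-elementary t.d.l.c.s.c.\ group contain an element of scale greater than $1$?
\end{question}

\end{document}
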